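\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\X}{\mathcal X}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\title{Quantum higher Teichm\"uller theory for maximal representations}
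\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantize the space of maximal representations into $\PSp(2n,\R)$, framed by full flags, of the fundamental group of a surface with nonempty boundary. For $q=e^{\pi i/2N}$ with $N\geq 3$ odd, we construct a unitary projective representation of the mapping class group and a compatible action of the quantized algebra of functions. The classical limit is the action of the mapping class group on maximal representations. The construction also applies to $\Theta$-positive representations into the split groups of types $B_n$ and $F_4$, and to all the real components for simply laced split groups, in particular to $\PSL(2,\R)$-representations of any Euler number. These results come from an extension of the Fock--Goncharov quantization of cluster varieties beyond the positive locus. The main step is to prove that Woronowicz's quantum exponential function satisfies the dilogarithm identities attached to periods of seeds.
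\end{abstract}

\maketitle

\section{Introduction}

Chekhov--Fock~\cite{CF} and Kashaev~\cite{Ka98} turned coordinates on the Teichm\"uller space of a punctured surface into selfadjoint operators, and flips into unitary operators built from Faddeev's quantum dilogarithm. They obtained infinite dimensional unitary projective representations of mapping class groups. Fock and Goncharov~\cite{FG09} extended this construction to the positive locus of any cluster variety. Together with the cluster structures of~\cite{FG06,Le,GS}, this quantizes the spaces of positive representations into split real groups.

Other higher Teichm\"uller spaces lie outside this theory: the spaces of maximal representations~\cite{BIW} and, more generally, of $\Theta$-positive representations~\cite{GW}. For the symplectic group, Alessandrini, Guichard, Rogozinnikov and Wienhard~\cite{AGRW} carried out the first part of the Fock--Goncharov program. They found noncommutative coordinates that detect maximality and have cluster-like flips; see~\cite{ABRRW,GK,GRW} for related developments. To our knowledge, no unitary quantization of these spaces has been constructed. The same is true of the non-Teichm\"uller components for $\PSL(2,\R)$, for which Kashaev~\cite{Ka05} introduced coordinates with quantization as a motivation.

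In this article we quantize both: the $\Theta$-positive representations into split groups, and all the real components for simply laced split groups.

\subsection{The semipositive locus}

Let $S$ be a compact connected oriented surface with nonempty boundary, and with a finite, possibly empty, set of marked points on the boundary. Unmarked boundary components are called punctures. We assume that $S$ has an ideal triangulation with at least two triangles, none of them self-folded.

Let $G$ be a split real adjoint simple group, not of type $G_2$. The moduli space of $G$-local systems on $S$ framed by full flags is birational to a cluster variety $\X$, whose coordinates are labelled by simple roots. We call a coordinate \emph{long} or \emph{short} according to its root. In the simply laced case all the coordinates are short. The \emph{semipositive locus} $\X^\flat\subset\X(\R)$ is the set of points whose long coordinates are positive. It does not depend on the chart, and it is all of $\X(\R)$ when $G$ is simply laced.

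\begin{teo}\label{teo:locus}
Let $G$ be of type $B_n$, $C_n$ \textup{(}$n\geq2$\textup{)} or $F_4$, and let $\Theta$ be the set of long simple roots. A Zariski generic real framed local system belongs to $\X^\flat$ if and only if it is $\Theta$-positive. In type $C_n$, this happens if and only if it is isomorphic to a maximal framed $\PSp(2n,\R)$-local system.
\end{teo}

By the classification in~\cite{GW}, these are all the positive structures on split groups other than Lusztig's.

\subsection{Quantization}

A chart meets $\X^\flat$ in a union of orthants, indexed by a finite set $\Sigma$. Let $2m$ be the rank of the Poisson structure, and let $\lambda$ record the logarithms of the absolute values of the Casimir monomials. Our Hilbert spaces are
\[\Hi_\lambda=L^2(\R^m)\otimes\ell^2(\Sigma).\]
We denote by $\mathcal O_t(\X)$ the $*$-algebra of quantum functions that are Laurent polynomials in every chart, and by $\Gamma$ the cluster modular group. The mapping class group of $S$ acts through $\Gamma$.

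\begin{teo}\label{teo:main}
Let $\X$ be as above or, more generally, any cluster variety with multipliers in $\{1,2\}$. Let $N\geq3$ be odd and $q=e^{\pi i/2N}$.
\begin{enumerate}
\item Every $\phi\in\Gamma$ determines, up to a scalar, a unitary operator $K(\phi)\colon\Hi_\lambda\to\Hi_{\phi\lambda}$, and $K(\phi\phi')=K(\phi)K(\phi')$ up to a scalar. In particular $\Gamma$ has a unitary projective representation on $\Hi_0$.
\item There are $*$-representations $\pi_\lambda$ of $\mathcal O_t(\X)$ on dense subspaces $\mathcal D_\lambda\subset\Hi_\lambda$, in which $t$ acts by $q$, such that $K(\phi)\mathcal D_\lambda=\mathcal D_{\phi\lambda}$ and
\[K(\phi)\,\pi_\lambda(a)\,K(\phi)^{-1}=\pi_{\phi\lambda}(\phi a).\]
\item The coordinates of all the charts act by selfadjoint operators. Under these operators, $\Hi_\lambda$ is the sum of pairwise inequivalent irreducible subspaces, one for each connected component of $\X^\flat$. These subspaces are permuted by $\Gamma$. The positive locus gives the representation of Fock and Goncharov.
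\item As $N\to\infty$, the operator $K(\phi)^{-1}$ sends states that concentrate at a generic point of $\X^\flat$ to states that concentrate at the transform of this point by~$\phi$.
\end{enumerate}
\end{teo}

The terms in (4) are defined in Section~\ref{sec:limit}. When $S$ has no marked point, $\lambda$ records the moduli of the peripheral eigenvalues, so the pure mapping class group acts on every $\Hi_\lambda$. Here are two special cases.

\begin{cor}\label{cor:cases}
Suppose that $S$ has no marked point, and put $\kappa=-\chi(S)$.
\begin{enumerate}
\item For $n\geq 2$, the framed maximal representations into $\PSp(2n,\R)$ are quantized by a unitary projective representation of the mapping class group on the sum of $2^{(n-1)(2n+1)\kappa}$ copies of $L^2(\R^m)$.
\item For $0<k\leq\kappa$, the framed representations into $\PSL(2,\R)$ of Euler number $k$ are quantized by a unitary projective representation of the mapping class group on the sum of $\binom{2\kappa}{\kappa+k}$ copies of $L^2(\R^m)$. For $k=0$, and up to conjugation by $\PGL(2,\R)$, the number of copies is $\frac12\binom{2\kappa}{\kappa}$.
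\end{enumerate}
\end{cor}

\subsection{The real quantum dilogarithm}

A mutation at a coordinate $X_e$ multiplies the other coordinates by powers of $1+X_e$. If $X_e<0$ it can change their signs, so its quantization has to mix the orthants. Let $\Phi^\hbar$ be Faddeev's function, with $\hbar=1/2N$. For a short coordinate we use the unitary operator
\[
R_e=\begin{cases}\Phi^\hbar(\log X_e)&\text{where }X_e>0,\\
\Phi^\hbar(\log|X_e|-\pi i)\,\bigl(1-i^N\rho_e|X_e|^N\bigr)&\text{where }X_e<0,\end{cases}
\]
in which $\rho_e$ performs the change of signs. For a long coordinate we use $R_e=\Phi^{2\hbar}(\log X_e)$.

The displayed function is Woronowicz's quantum exponential function~\cite{Wo}. Our values of $\hbar$ are those for which Woronowicz and Zakrzewski~\cite{WZ} used it to solve the pentagon equation of the quantum $ax+b$ group. We prove that it satisfies every relation between mutations.

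\begin{teo}\label{teo:identity}
Consider a period of a seed with multipliers in $\{1,2\}$. Let $\varepsilon_1,\dots,\varepsilon_\ell$ be its tropical signs and $c_1,\dots,c_\ell$ its positive $c$-vectors \textup{(}Section~\ref{sec:ext}\textup{)}. Then, on every $\Hi_\lambda$,
\[R_{c_1}^{\varepsilon_1}\cdots R_{c_\ell}^{\varepsilon_\ell}=\Id.\]
\end{teo}

\subsection{Comparison with Fock--Goncharov's quantization}

It is explained in~\cite[Section~1.3]{AGRW} that the Fock--Goncharov coordinates do not give global charts on the space of maximal representations. We use them nevertheless. The space is then cut into orthants, and the operators $R_e$ glue the orthants back together.

The outline of the proof is that of~\cite{FG09}: two commuting quantum cluster algebras act on the Hilbert space, and one studies their maximal common domain. There are two differences. First, a difference of $q$-commuting positive operators need not be essentially selfadjoint, so boundary conditions between the orthants must be imposed and preserved along arbitrary sequences of mutations. To encode them, we replace the modular dual algebra by a second copy of the same quantum cluster algebra, specialized at a fourth root of unity, whose generators change the signs. Second, we cannot rely on the irrationality of $\hbar$, on a deformation of $\hbar$, or on the density of test vectors in the maximal domain. We localize at cluster variables instead, which reduces the problem to a single exchange relation. The analytic results of~\cite{FG09} are not used.

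Signed mutations and the form of Theorem~\ref{teo:identity} come from~\cite{Ke,KN}; see also~\cite{Kim}. For complex groups, quantizations at integer level were constructed in~\cite{AK,Di}.

Let us state the limits of our results. At a puncture, a framing by a full flag exists only if the peripheral holonomy has real eigenvalues. There is no such restriction if every boundary component is marked. Groups that are not split are not treated. Finally, we do not determine all the admissible values of $q$. Some restriction on $q$ is to be expected, as it is for compact groups, since the space of~\cite{AGRW} retracts onto an $\mathrm O(n)$-character variety.

\subsection*{Structure of the article}
Section~\ref{sec:seeds} contains the cluster algebra that we need. Theorem~\ref{teo:locus} is proved in Section~\ref{sec:geom}. The operators are introduced in Section~\ref{sec:weyl}, and Theorem~\ref{teo:identity} is proved in Section~\ref{sec:schwartz}. In Section~\ref{sec:rep} we deduce Theorem~\ref{teo:main} and Corollary~\ref{cor:cases}.

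\section{Seeds and real loci}\label{sec:seeds}

In this section we fix conventions for mutations, describe the components of the semipositive locus, and state the results on quantum cluster algebras that will be used.

\subsection{Signed mutations}

Let $\Lambda$ be a lattice with an integral skew form $\omega$. A \emph{seed} is a basis $\e=(e_i)_{i\in I}$ together with multipliers $d_i\in\{1,2\}$ such that $\omega(e_i,\Lambda)\subset d_i\Z$. The vector $e_i$ is \emph{short} if $d_i=1$ and \emph{long} if $d_i=2$. For $k\in I$ and $\varepsilon=\pm1$, the seed $\mu_k^\varepsilon\e$ has the same multipliers and the basis
\begin{equation}\label{eq:mut}
e_k'=-e_k,\qquad e_i'=e_i+\max\bigl(0,\varepsilon\,\omega(e_i,e_k)/d_k\bigr)\,e_k\quad(i\neq k).
\end{equation}
The mutation $\mu_k^{-\varepsilon}$ undoes $\mu_k^\varepsilon$. A \emph{path} is a sequence of signed mutations. We fix an initial seed and only consider seeds joined to it by a path. The vectors $\pm e_i$ of these seeds are the \emph{seed vectors}. For a seed vector $e$ with multiplier $d$, put
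\[\nu_e(v)=\omega(e,v)/d,\qquad g_e(v)=v+\nu_e(v)e.\]
Then $g_e$ is an isometry of $(\Lambda,\omega)$.

The quantum torus $\T$ has the basis $(T_v)_{v\in\Lambda}$ over $\Z[t^{\pm1}]$, with $T_vT_w=t^{\omega(v,w)}T_{v+w}$. It carries the anti-involution $t^*=t^{-1}$, $T_v^*=T_v$. An isometry $g$ acts by $T_v\mapsto T_{gv}$. Put $\Pi_n(y)=\prod_{j=1}^n(1+t^{d(2j-1)}y)$. Conjugation by the formal product $\prod_{j\geq1}(1+t^{d(2j-1)}T_e)^{-1}$ defines a $*$-automorphism $\theta_e$ of the fraction field of $\T$. With $n=\nu_e(v)$, one has
\begin{equation}\label{eq:theta}
\theta_e(T_v)=T_v\Pi_n(T_e)\ \text{ if }n\geq0,\qquad \theta_e^{-1}(T_v)=\Pi_{-n}(T_e)T_v\ \text{ if }n\leq0.
\end{equation}
In particular $\theta_e(T_v)=T_v+T_{v+e}$ if $n=1$. For $e=e_k$, these formulas give
\begin{equation}\label{eq:signs}
\mu_k^-\e=g_e(\mu_k^+\e),\qquad\theta_e\theta_{-e}=\theta_{-e}\theta_e=g_e.
\end{equation}

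Let $\gamma$ be a path with signs $\varepsilon_1,\dots,\varepsilon_\ell$, and let $c_j$ be $\varepsilon_j$ times the vector at which its $j$-th mutation is performed. We set
\[\theta_\gamma=\theta_{c_1}^{\varepsilon_1}\circ\dots\circ\theta_{c_\ell}^{\varepsilon_\ell}.\]
If $\gamma$ starts at the initial seed and ends at $\e$, the elements $\theta_\gamma(T_{e_i})$ are the usual quantum $\X$-coordinates of~\cite{FG09}, whatever the signs are. At $t=1$, the maps $\theta_\gamma$ glue copies of the torus with character lattice $\Lambda$ into the cluster variety $\X$. The algebra $\mathcal O_t(\X)$ consists of the elements $a$ such that $\theta_\gamma^{-1}a\in\T$ for every path $\gamma$ from the initial seed.

Consider the pairs $(\gamma,g)$ in which $\gamma$ starts at the initial seed, and $g$ is an isometry sending the initial seed to the end of $\gamma$, up to a permutation of $I$ that preserves the multipliers. The \emph{cluster modular group} $\Gamma$ is the group formed by the automorphisms $\theta_\gamma\circ g$ at $t=1$.

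\subsection{Components of the semipositive locus}

Let $\Lambda_0$ be the subgroup generated by $2\Lambda$ and the long vectors of a seed. It does not depend on the seed, because the coefficient in~\eqref{eq:mut} is even when $e_i$ is long and $e_k$ is short. For the same reason it is preserved by every $g_e$. Put
\[\Sigma=\Hom(\Lambda/\Lambda_0,\{\pm1\}).\]
A real point $\xi\in\Hom(\Lambda,\R^\times)$ of a chart is \emph{semipositive} if $\sgn\xi\in\Sigma$.

Let $\mathcal G$ be the group generated by the $g_{e_i}$. It does not depend on the seed either, since $e_i'$ is $e_i$ or $g_{e_k}^{\pm1}e_i$ for $i\neq k$. The following lemma is a variant of results of~\cite{SSVZ,GSV}.

\begin{lem}\label{lem:comp}
Semipositivity does not depend on the chart. The map $\xi\mapsto\sgn\xi$ induces a bijection between the connected components of $\X^\flat$ and the orbits of $\mathcal G$ in $\Sigma$.
\end{lem}

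\begin{proof}
A mutation at $e$ multiplies $\xi(v)$ by $(1+\xi(\pm e))^{\nu_e(v)}$. It therefore replaces $s=\sgn\xi$ by $s$ or by $s\circ g_e$. So the $\mathcal G$-orbit of the sign vector is the same in any two charts on a dense subset of their overlap. Being locally constant, it is the same on the whole overlap.

Conversely, if $s(e_k)=-1$, the orthant $s$ of the chart obtained by mutating at $k$ meets both the orthants $s$ and $s\circ g_{e_k}$ of the initial chart. If $s(e_k)=1$, these two orthants are equal. Since the initial chart is dense, the lemma follows.
\end{proof}

\subsection{The principal extension}\label{sec:ext}

Let $\widehat\Lambda=\Lambda\oplus\bigoplus_{i\in I}\Z\hat e_i$. We extend $\omega$ by $\omega(\hat e_i,\hat e_j)=0$ and $\omega(\hat e_i,e_j)=d_j\delta_{ij}$, where $(e_j)$ is the initial seed. This form is nondegenerate. The formulas for $\nu_e$, $g_e$ and $\theta_e$ make sense on $\widehat\Lambda$ and on its quantum torus $\widehat\T$.

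For a seed $\e$, let $\U_\e$ be the algebra of the elements $a\in\widehat\T$ such that $\theta_\gamma^{-1}a\in\widehat\T$ for every path $\gamma$ from $\e$. If $\gamma$ goes from $\e$ to $\e'$, then $\theta_\gamma(\U_{\e'})=\U_\e$. For the initial seed, $\U_\e$ contains $\mathcal O_t(\X)$.

A path from the initial seed is \emph{tropical} if all its vectors $c_j$ are nonnegative combinations of the initial vectors. A \emph{period} is a tropical path that ends at a permutation of the initial seed. For a tropical path,
\begin{equation}\label{eq:series}
\theta_\gamma(T_v)=T_v\cdot(\text{a power series in the initial }T_{e_i}\text{ with constant term }1).
\end{equation}

\begin{prop}[\cite{BZ,GHKK,Na}]\label{prop:cluster}
\leavevmode
\begin{enumerate}
\item For every seed $\e$ there are $v_i\in\widehat\Lambda$ with $\omega(v_i,e_j)=d_j\delta_{ij}$. If $u\in\widehat\Lambda$ satisfies $\omega(e_j,u)\leq0$ for all $j$, then $T_u\in\U_\e$.
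\item Every sequence of indices underlies a tropical path.
\item If $\gamma$ is a period, then $\theta_\gamma$ is the identity of $\widehat\T$.
\end{enumerate}
\end{prop}

\begin{proof}
We only have to translate known statements. For the initial seed, the vectors $p_j=e_j-\sum_i d_i^{-1}\omega(e_j,e_i)\hat e_i$ are orthogonal to $\Lambda$. The $T_{\hat e_i}$ and the $T_{p_j}$ are the mutable and the frozen variables of a quantum seed with principal coefficients in the sense of~\cite{BZ}. Its exchange relation is the formula $\theta_e(T_v)=T_v+T_{v+e}$. The cluster variables at the end $\e$ of a path $\gamma$ are the $\theta_\gamma(T_{v_i})$, where $(v_i,p_j)$ is a basis of $\widehat\Lambda$ and $\omega(v_i,e_j)=d_j\delta_{ij}$.

The elements $T_u$ in (1) are thus cluster monomials, with the frozen variables inverted, and (1) is the quantum Laurent phenomenon~\cite[Section~5]{BZ}. Statement (2) is the sign coherence of $c$-vectors~\cite[Corollary~5.5]{GHKK}.

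For a period, the $C$-matrix is a permutation matrix. Hence the classical seed with principal coefficients returns to itself up to this permutation~\cite[Section~4]{Na}. So does the quantum seed, because the quantum and classical exchange graphs coincide~\cite[Theorem~6.1]{BZ}. Thus $\theta_\gamma$ sends monomials to monomials, and (3) follows from~\eqref{eq:series}.
\end{proof}

\section{Maximal and $\Theta$-positive local systems}\label{sec:geom}

In this section we recall the cluster coordinates on framed local systems, and prove Theorem~\ref{teo:locus} by computing the signature of a symmetric matrix.

\subsection{Coordinates}

Fix a pinning of $G$, with Cartan subgroup $A$, opposite Borel subgroups $B^\pm$, simple roots $\Delta$, and root subgroups $u_\alpha\colon\R\to B^+$. For a word $\mathbf i=(\alpha_1,\dots,\alpha_r)$, put $u_{\mathbf i}(a)=u_{\alpha_1}(a_1)\cdots u_{\alpha_r}(a_r)$. If $\mathbf i$ is a reduced word for $w$ and no $a_j$ vanishes, then $u_{\mathbf i}(a)\in B^-wB^-$.

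We use two properties of the cluster structure of Goncharov and Shen~\cite{GS}. This structure is obtained by amalgamation~\cite{FGa} and generalizes those of~\cite{FG06,Le}.
\begin{enumerate}
\item[(G1)] Take a triangulation without self-folded triangles. Choose in each triangle a corner and a reduced word for the longest element $w_0$. These data determine a seed and a chart, whose indices are distributed among the triangles and the interior edges. Any two such charts are related by mutations, so that the mapping class group maps to $\Gamma$. A change of the choices in one triangle only uses mutations at indices of this triangle.
\item[(G2)] Let $E$ be an interior edge. Suppose that the corners chosen in the two adjacent triangles are at the same end of $E$, and let $\mathbf i'$, $\mathbf i$ be their words. Generically, the four flags around $E$ can be written
\[\bigl(B^+,\ u_{\mathbf i'}(a')^{-1}B^-,\ B^-,\ u_{\mathbf i}(a)B^-\bigr)\]
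with nonzero parameters. The coordinates attached to $E$ and to the two triangles are then, up to inversion, the ratios of two successive parameters of the same simple root in the sequence $(a',a)$. The multiplier of such a coordinate is $2$ if the root is long, and $1$ otherwise.
\end{enumerate}

\subsection{The symplectic case}

In $\Sp(2r,\R)$ the unipotent radical of $B^+$ is $\Sym(r,\R)\rtimes U_L$. Here $U_L$ is the group of unipotent upper triangular $r\times r$ matrices, acting by congruence. The short simple root subgroups generate $U_L$. The long one consists of the multiples of the elementary matrix $E_{rr}\in\Sym(r,\R)$. Let $w_L$ be the longest element of the group generated by the short simple reflections.

\begin{lem}\label{lem:sp}
Let $\mathbf i$ be a reduced word for $w_0w_L$ and suppose that no $a_j$ vanishes. Write $u_{\mathbf i}(a)=\exp(M)\,l$ with $M\in\Sym(r,\R)$ and $l\in U_L$. Then $\mathbf i$ has $r$ long letters, $M$ is nondegenerate, and its signature is the sum of the signs of the long parameters.
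\end{lem}

\begin{proof}
The inversions of $w_0w_L$ are the roots occurring in $\Sym(r,\R)$, and $r$ of them are long. Hence $r$ letters are long. Moving the short factors to the right gives
\[M=\sum_{\alpha_j\text{ long}}a_j\,z_j\,{}^T\!z_j\]
for some vectors $z_j\in\R^r$. Since $u_{\mathbf i}(a)\in B^-w_0w_LB^-$, this element moves the Lagrangian fixed by $B^-$ to a transverse one. This means that $M$ is invertible. So the $r$ vectors $z_j$ form a basis, and the lemma follows.
\end{proof}

\subsection{Positive quadruples}

Let $G$ and $\Theta$ be as in Theorem~\ref{teo:locus}. Let $P^\pm\supset B^\pm$ be the parabolic subgroups whose Levi factor $L$ has the simple roots $\Delta\smallsetminus\Theta$. Define $U_L$ and $w_L$ from the short simple roots, as above.

For $\alpha\in\Theta$, let $\mathfrak u_\alpha$ be the sum of the root spaces of the roots congruent to $\alpha$ modulo $\Delta\smallsetminus\Theta$. Let $w_\alpha w_L$ be the longest element of the Weyl group of $(\Delta\smallsetminus\Theta)\cup\{\alpha\}$. Exactly one $\alpha\in\Theta$ is adjacent to a short simple root. For this root the subsystem has type $C_r$, where $r=2,n,3$ for $B_n,C_n,F_4$ respectively. Then $\mathfrak u_\alpha=\Sym(r,\R)$, and $\mathfrak c_\alpha$ denotes the cone of positive definite matrices. For the other roots in $\Theta$, we have $\mathfrak u_\alpha=\R$ and $\mathfrak c_\alpha=\R_{>0}$, and $w_\alpha$ is a simple reflection.

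We recall the following from~\cite{GW}. The $w_\alpha$ normalize $L$, and the identity component $L^\circ$ of $L(\R)$ preserves the cones. There is a factorization $w_0=w_{\beta_1}\cdots w_{\beta_p}w_L$ in which the lengths add, and the positive semigroup is
\[U^{>0}=\exp(\mathfrak c_{\beta_1})\cdots\exp(\mathfrak c_{\beta_p}).\]
A quadruple of partial flags is \emph{positive} if it is a $G(\R)$-translate of $(P^+,u'^{-1}P^-,P^-,uP^-)$ with $u,u'\in U^{>0}$. This notion is invariant under dihedral permutations. A framed local system is $\Theta$-\emph{positive} if the quadruple around each interior edge of a triangulation is positive; see~\cite{GRW}.

Let $\mathbf i$ be a concatenation of reduced words for $w_{\beta_1},\dots,w_{\beta_p},w_L$.

\begin{lem}\label{lem:theta}
Suppose that no $a_j$ vanishes. Then $u_{\mathbf i}(a)\in U^{>0}U_L$ if and only if all the long parameters are positive.
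\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:sp} to the blocks of type $C_r$, and move the factors in $U_L$ to the right. We obtain
\[u_{\mathbf i}(a)=\exp(M_1)\cdots\exp(M_p)\,l,\qquad M_j\in\mathfrak u_{\beta_j},\quad\exp(M_j)\in P^-w_{\beta_j}P^-,\quad l\in U_L.\]
Moreover $M_j\in\mathfrak c_{\beta_j}$ if and only if the long parameters of the $j$-th block are positive.

Every element of $U^{>0}U_L$ has a factorization of this form with all the $M_j$ in the cones. So it is enough to see that such a factorization is unique. The $w_{\beta_j}$ normalize $L$ and their lengths add. By the Bruhat decomposition, the product therefore determines all the cosets $\exp(M_1)\cdots\exp(M_j)P^-$. These cosets determine the $M_j$, because $P^-$ meets the unipotent radical of $P^+$ trivially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:locus}]
Fix a triangulation without self-folded triangles. Consider a real framed local system that is generic for the finitely many charts and mutation sequences attached to it by (G1).

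Let $E$ be an interior edge. Choose the corners as in (G2), with the word $\mathbf i$ in both triangles. The stabilizer of $(P^+,P^-)$ is $L(\R)=L^\circ A(\R)$. The group $L^\circ$ contains $U_L$ and normalizes $U^{>0}$. The group $A(\R)$ rescales the parameters of the different simple roots by independent nonzero factors. By Lemma~\ref{lem:theta}, the quadruple around $E$ is thus positive if and only if, for each $\alpha\in\Theta$, all the parameters of $\alpha$ in $(a',a)$ have the same sign. By (G2), this says that the long coordinates of $E$ and of its two triangles are positive.

This last condition is preserved by mutations at indices of the two triangles. Indeed a mutation at a short index multiplies the long coordinates by squares. A mutation at a positive long coordinate inverts it and multiplies the others by positive numbers. By (G1), the condition can therefore be tested in any chart attached to the triangulation. Letting $E$ vary proves the first statement.

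In type $C_n$, the group $G(\R)$ is generated by $\PSp(2n,\R)$ and an antisymplectic element, which reverses the Maslov index. A quadruple is positive exactly when its two triangles both have Maslov index $n$, or both $-n$. So $\Theta$-positivity means that, possibly after an antisymplectic conjugation, all the triangles in the universal cover have index $n$. The holonomy then lies in $\PSp(2n,\R)$, and this condition is maximality by~\cite[Sections~4.12 and~4.13]{AGRW}.
\end{proof}

\section{Weyl systems and the real quantum dilogarithm}\label{sec:weyl}

In this section we construct two commuting representations of the quantum torus, and an operator that implements a mutation in both of them. From now on $N\geq3$ is odd and
\[\hbar=\frac1{2N},\qquad q=e^{\pi i\hbar},\qquad Q=q^{N^2}=i^N,\qquad\text{so that }Q^2=-1.\]
Inner products are linear in the first variable.

\subsection{Weyl systems with signs}

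Let $M$ be $\Lambda$ or $\widehat\Lambda$. A \emph{Weyl system} is a strongly continuous family of unitary operators $E(u)=e^{ix_u}$, $u\in M_\R$, such that $E(u)E(v)=q^{-\omega(u,v)}E(u+v)$. It satisfies
\begin{equation}\label{eq:transl}
E(u)\,x_v\,E(u)^{-1}=x_v+2\pi\hbar\,\omega(v,u).
\end{equation}
By the Stone--von Neumann theorem, an irreducible Weyl system is determined by the linear form $\lambda\colon u\mapsto x_u$ on the radical of $\omega$.

Let $\Sigma_M$ be the group of homomorphisms $M\to\{\pm1\}$ that are trivial on the long seed vectors. On $\ell^2(\Sigma_M)$, let $\sigma_v$ be the multiplication by $s\mapsto s(v)$, and let $\rho_v$ be the translation by $(-1)^{\omega(v,\cdot)}\in\Sigma_M$. Both are representations of $M/2M$, and
\[\sigma_v\rho_w=(-1)^{\omega(v,w)}\rho_w\sigma_v,\qquad\sigma_e=\rho_e=1\ \text{ if $e$ is long}.\]

Let $\Hi$ be the tensor product of an irreducible Weyl system with $\ell^2(\Sigma_M)$. We write $\Hi_\lambda$ if $M=\Lambda$, and $\widehat\Hi$ if $M=\widehat\Lambda$. For $v\in M$ we define selfadjoint operators
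\[X_v=\sigma_ve^{x_v},\qquad Z_v=\rho_ve^{Nx_v}.\]

Let $W\subset\Hi$ be the space of vectors $w$ for which $u\mapsto E(u)w$ extends to an entire function. It is stable under $\sigma_v$, $\rho_v$ and $e^{x_u}=E(-iu)$. Analytic continuation of the Weyl relations gives, on $W$,
\[X_vX_w=q^{\omega(v,w)}X_{v+w},\qquad Z_vZ_w=Q^{\omega(v,w)}Z_{v+w},\qquad X_vZ_w=Z_wX_v.\]
So we have two commuting $*$-representations $a\mapsto X(a)$ and $a\mapsto Z(a)$ of the quantum torus on $W$, in which $t$ acts by $t_X=q$ and $t_Z=Q$. The letter $Y$ will stand for $X$ or $Z$.

Let $g$ be an isometry of $M$ that preserves $\Sigma_M$. There is a unitary operator between the Weyl systems of parameters $\lambda$ and $\lambda\circ g^{-1}$ that conjugates $x_v$ to $x_{gv}$, and it is unique up to a scalar. We denote by $U_g$ its tensor product with the permutation $s\mapsto s\circ g^{-1}$. Then $U_gW=W$ and $U_gY_vU_g^{-1}=Y_{gv}$.

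\begin{lem}\label{lem:core}
For every $f\in\Hi$ there are $w_j\in W$ such that $e^{x_u}w_j\to e^{x_u}f$ for every $u$ with $f\in\Dom e^{x_u}$. In particular $W$ is dense, and is a core for every $Y_v$.
\end{lem}

\begin{proof}
Take $w_j=\int\chi_j(v)E(v)f\,dv$, where $(\chi_j)$ is a Gaussian approximate identity on $M_\R$. Then $E(u)w_j=\int\chi_j(v-u)q^{-\omega(u,v)}E(v)f\,dv$ is entire in $u$. If $f\in\Dom e^{x_u}$, then~\eqref{eq:transl} gives
\[e^{x_u}w_j=\int\chi_j(v)\,e^{-2\pi\hbar\omega(u,v)}E(v)e^{x_u}f\,dv\longrightarrow e^{x_u}f.\qedhere\]
\end{proof}

\begin{lem}\label{lem:shift}
Let $e,u\in M_\R$ and $b=2\pi\hbar\,\omega(e,u)$. Let $\Psi$ be holomorphic near the closed strip between $\R$ and $\R-ib$, with at most exponential growth in this strip. For $w\in W$, the vector $\Psi(x_e)w$ belongs to $\Dom e^{x_u}$, and
\[e^{x_u}\Psi(x_e)w=\Psi(x_e-ib)\,e^{x_u}w.\]
\end{lem}

\begin{proof}
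For real $r$ we have $E(ru)\Psi(x_e)w=\Psi(x_e+br)E(ru)w$. Write $\Psi(z)=\Psi_0(z)\cosh(\delta z)^k$, with $\delta$ small and $k$ large, so that $\Psi_0$ is bounded and holomorphic in the strip. This shows that the right hand side extends continuously to $-1\leq\operatorname{Im}r\leq0$, holomorphically in the interior. By the spectral theorem, the existence of such an extension means that $\Psi(x_e)w\in\Dom e^{x_u}$, and its value at $r=-i$ is $e^{x_u}\Psi(x_e)w$.
\end{proof}

\subsection{Functional equations}

For $h>0$, Faddeev's function~\cite{Fa} is defined for $|\operatorname{Im}z|<\pi(1+h)$ by
\begin{equation}\label{eq:Phi}
\Phi^h(z)=\exp\Bigl(-\frac14\int_\Omega\frac{e^{-ipz}}{\sinh(\pi p)\sinh(\pi hp)}\frac{dp}p\Bigr),
\end{equation}
where $\Omega$ is the real line, indented above $0$. We use its standard properties, in the normalization of~\cite{FG09}. It is meromorphic, and holomorphic for $\operatorname{Im}z>-\pi(1+h)$. It tends to $1$ as $\operatorname{Re}z\to-\infty$, uniformly in horizontal strips. It satisfies
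\begin{gather}
\Phi^h(z+2\pi ih)=(1+e^{z+\pi ih})\Phi^h(z),\qquad\Phi^h(z+2\pi i)=(1+e^{(z+\pi i)/h})\Phi^h(z),\label{eq:diff}\\
\overline{\Phi^h(\bar z)}=\Phi^h(z)^{-1},\qquad\Phi^h(z)\Phi^h(-z)=C_h\,e^{z^2/4\pi ih},\quad|C_h|=1.\label{eq:inv}
\end{gather}
In particular it has at most exponential growth in closed horizontal strips without poles.

For $\sigma,\rho\in\{\pm1\}$, put
\begin{gather*}
F_1(z,1,\rho)=\Phi^\hbar(z),\qquad F_1(z,-1,\rho)=\Phi^\hbar(z-\pi i)(1-Q\rho e^{Nz}),\\
F_2(z,1,1)=\Phi^{2\hbar}(z).
\end{gather*}
When $d=2$, only $\sigma=\rho=1$ is considered. For $d\in\{1,2\}$, define
\begin{align*}
y_X(z,\sigma,\rho)&=\sigma e^z,&\tau_X(z,\sigma,\rho)&=(z+2\pi id\hbar,\ \sigma,\ (-1)^d\rho),\\
y_Z(z,\sigma,\rho)&=\rho e^{Nz},&\tau_Z(z,\sigma,\rho)&=(z+\pi id,\ (-1)^d\sigma,\ \rho).
\end{align*}
Then $y_Y\circ\tau_Y=t_Y^{2d}y_Y$.

\begin{lem}\label{lem:F}
The function $F_d$ has modulus $1$ for real $z$ and tends to $1$ as $z\to-\infty$. It is holomorphic near the closed upper half plane, and $1/F_d$ is holomorphic near the closed lower half plane. Both have at most exponential growth in the horizontal strips of these half planes. Furthermore
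\begin{gather}
F_d\circ\tau_Y=(1+t_Y^d\,y_Y)\,F_d\qquad(Y=X,Z),\label{eq:Fdiff}\\
F_d(z,\sigma,\rho)F_d(-z,\sigma,\rho)=C_{d\hbar}\,e^{z^2/4\pi id\hbar}\,\rho^{(1-\sigma)/2}.\label{eq:Finv}
\end{gather}
\end{lem}

\begin{proof}
For $d=2$ these are the properties of $\Phi^{1/N}$, since $e^{\pi iN}=Q^2$. Let $d=1$ and $\Phi=\Phi^\hbar$. By~\eqref{eq:diff},
\begin{equation}\label{eq:split}
\frac{\Phi(z+\pi i)}{\Phi(z-\pi i)}=1+e^{2Nz}=(1-Q\rho e^{Nz})(1+Q\rho e^{Nz}).
\end{equation}
With~\eqref{eq:inv} this gives $|\Phi(z-\pi i)|^2=(1+e^{2Nz})^{-1}$ for real $z$, hence $|F_1|=1$. The claims about $F_1$ in the upper half plane are clear, and those about $1/F_1$ follow by reflection.

The function $\rho e^{Nz}$ is invariant under $\tau_X$, so~\eqref{eq:Fdiff} for $X$ is the first equation in~\eqref{eq:diff}. Since $N$ is odd, $F_1(z+\pi i,-1,\rho)=\Phi(z)(1+Q\rho e^{Nz})$. This is~\eqref{eq:Fdiff} for $Z$ and $\sigma=1$. The case $\sigma=-1$ is~\eqref{eq:split}.

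For $\sigma=1$, \eqref{eq:Finv} is~\eqref{eq:inv}. For $\sigma=-1$, we have
\[(1-Q\rho e^{Nz})(1-Q\rho e^{-Nz})=-Q\rho e^{Nz}(1+e^{-2Nz}).\]
By~\eqref{eq:split} at $-z$, the left hand side of~\eqref{eq:Finv} is therefore
\[-Q\rho e^{Nz}\,\Phi(z-\pi i)\Phi(\pi i-z)=-Q\rho e^{Nz}\,C_\hbar\,e^{z^2/4\pi i\hbar}e^{-Nz}Q=C_\hbar\,e^{z^2/4\pi i\hbar}\rho.\qedhere\]
\end{proof}

\subsection{Mutation operators}

\begin{df}
For a seed vector $e$ with multiplier $d$, let $R_e=F_d(x_e,\sigma_e,\rho_e)$. For a path $\gamma$, let $K_\gamma=R_{c_1}^{\varepsilon_1}\cdots R_{c_\ell}^{\varepsilon_\ell}$.
\end{df}

The three arguments of $F_d$ commute, so $R_e$ is unitary. Conjugation by $e^{x_e^2/4\pi id\hbar}$ sends $x_v$ to $x_{g_ev}$, and $\rho_e^{(1-\sigma_e)/2}$ is the permutation of $\Sigma_M$ induced by $g_e$. Hence~\eqref{eq:Finv} says that
\begin{equation}\label{eq:gauss}
R_eR_{-e}=R_{-e}R_e=U_{g_e}\quad\text{up to a scalar}.
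\end{equation}

\begin{rem}
Suppose that $X_e<0$ and $\rho_e\neq1$. Then $R_e$ keeps the signs with probability $(1+|X_e|^{2N})^{-1}$ and changes them otherwise. As $N\to\infty$ this tends to the classical rule, by which the signs change exactly when $X_e<-1$.
\end{rem}

\begin{lem}\label{lem:test}
Let $e$ be a seed vector, $v\in M$, $n=\nu_e(v)$, and $w\in W$.
\begin{enumerate}
\item If $n\leq0$, then $R_ew\in\Dom Y_v$ and $Y_vR_ew=R_eY(\theta_e^{-1}T_v)w$.
\item If $n\geq0$, then $R_e^{-1}w\in\Dom Y_v$ and $Y_vR_e^{-1}w=R_e^{-1}Y(\theta_eT_v)w$.
\item Suppose that $n=1$ and $\sigma_ew=w$. If $Y=Z$, suppose also that $e$ is short. Then $R_ew\in\Dom Y_v\cap\Dom Y_{v+e}$ and $(Y_v+Y_{v+e})R_ew=R_eY_vw$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F,\tau,y$ for $F_d,\tau_Y,y_Y$, and evaluate all functions at $(x_e,\sigma_e,\rho_e)$. By Lemma~\ref{lem:shift} and the commutation rule for $\sigma$ and $\rho$, we have $Y_v\Psi w=(\Psi\circ\tau^{-n})Y_vw$ whenever $\Psi$ satisfies the hypotheses of that lemma in the corresponding strip. Iterating~\eqref{eq:Fdiff} gives $F\circ\tau^k=\Pi_k(y)F$ for $k\geq0$.

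For (1), take $\Psi=F$. We get $Y_vR_ew=R_e\Pi_{-n}(Y_e)Y_vw$. For (2), take $\Psi=1/F$. We get
\[Y_vR_e^{-1}w=R_e^{-1}\Pi_n(t_Y^{-2dn}Y_e)Y_vw=R_e^{-1}Y_v\Pi_n(Y_e)w.\]
In both cases we conclude by~\eqref{eq:theta}.

In (3) we have $R_ew=\Phi^h(x_e)w$ with $h=d\hbar<1$. The strip to be crossed lies below the real axis, and its width is $2\pi h$ for $X$ and $\pi$ for $Z$. Both widths are smaller than $\pi(1+h)$, so Lemma~\ref{lem:shift} applies to $Y_v$ and to $Y_{v+e}$. On $W$ we have $Y_{v+e}=t_Y^{-d}Y_eY_v$. Therefore
\begin{align*}
(X_v+X_{v+e})R_ew&=\Phi^h(x_e-2\pi ih)(1+q^{-d}X_e)X_vw,\\
(Z_v+Z_{v+e})R_ew&=\Phi^\hbar(x_e-\pi i)(1-QZ_e)Z_vw.
\end{align*}
Since $\sigma_e=1$ on $X_vw$, the first expression is $R_eX_vw$ by~\eqref{eq:diff}. Since $\sigma_e=-1$ on $Z_vw$, the second one is $R_eZ_vw$ by the definition of $F_1$.
\end{proof}

\section{Schwartz spaces and dilogarithm identities}\label{sec:schwartz}

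The operators $R_e$ do not preserve $W$, so Lemma~\ref{lem:test} cannot be iterated. In this section we introduce larger spaces that are preserved, and we deduce Theorem~\ref{teo:identity}. We work in $\widehat\Hi$ until Section~\ref{sec:descent}.

\subsection{Invariance under mutation}

Let $W^\times\supset\widehat\Hi$ be the space of all antilinear forms on $W$. The two actions of $\widehat\T$ extend to commuting actions on $W^\times$, by $\langle Y(a)f,w\rangle=\langle f,Y(a^*)w\rangle$. By Lemma~\ref{lem:core}, a vector $f\in\widehat\Hi$ satisfies $Y(T_v)f\in\widehat\Hi$ if and only if $f\in\Dom Y_v$. In this case $Y(T_v)f=Y_vf$.

\begin{df}
The \emph{Schwartz space} of a seed $\e$ is
\[\Sc_\e=\{f\in\widehat\Hi\mid X(a)Z(b)f\in\widehat\Hi\text{ for all }a,b\in\U_\e\}.\]
\end{df}

It contains $W$, and it is stable under $X(\U_\e)$ and $Z(\U_\e)$.

\begin{prop}\label{prop:schwartz}
Let $\gamma$ be a path from $\e$ to $\e'$. Then $K_\gamma^{-1}\Sc_\e=\Sc_{\e'}$, and
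\begin{equation}\label{eq:int}
K_\gamma^{-1}\,Y(a)f=Y(\theta_\gamma^{-1}a)\,K_\gamma^{-1}f
\end{equation}
for all $f\in\Sc_\e$, $a\in\U_\e$ and $Y\in\{X,Z\}$.
\end{prop}

\begin{proof}
It is enough to prove~\eqref{eq:int}, as an equality in $W^\times$, for a single mutation. Indeed, applying it to $Z$ and then to $X$ gives $K_\gamma^{-1}\Sc_\e\subset\Sc_{\e'}$. The inverse mutation gives equality, and one can then compose mutations. By~\eqref{eq:signs} and~\eqref{eq:gauss}, a negative mutation is a positive one followed by transport of structure under $g_{e_k}$. So we may assume that $\e'=\mu_k^+\e$.

Write $e=e_k$, $R=R_e$ and $\theta=\theta_e$. Let $\mathcal A$ be the set of the $a\in\U_\e$ for which~\eqref{eq:int} holds for all $f\in\Sc_\e$ and both $Y$. It is a subalgebra, because $\Sc_\e$ is stable under both actions. We prove that $\mathcal A=\U_\e$ in three steps.

\smallskip
\emph{Step 1: $\mathcal A$ contains every monomial $T_u\in\U_\e$ with $\nu_e(u)\leq0$.} Let $f\in\Sc_\e$, so that $f\in\Dom Y_u$. For $w\in W$, Lemma~\ref{lem:test}(1) gives
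\[\langle R^{-1}Y_uf,w\rangle=\langle f,Y_uRw\rangle=\langle R^{-1}f,Y(\theta^{-1}T_u)w\rangle.\]
Since $\theta^{-1}T_u$ is $*$-invariant, this is~\eqref{eq:int}.

\smallskip
\emph{Step 2: $\mathcal A$ contains the new cluster variable.} Let $v$ be the vector $v_k$ of Proposition~\ref{prop:cluster}(1) for the seed $\e'$. Then $\nu_e(v)=1$ and $T_v\in\U_{\e'}$. Hence
\[b=\theta(T_v)=T_v+T_{v+e}\in\U_\e.\]
Let $f\in\Sc_\e$ and $f'=R^{-1}f$. If $f'\in\Dom Y_v$, then Lemma~\ref{lem:test}(2) gives, for $w\in W$,
\[\langle RY_vf',w\rangle=\langle f',Y_vR^{-1}w\rangle=\langle f,Y(b)w\rangle=\langle Y(b)f,w\rangle.\]
This is~\eqref{eq:int} for $b$ and $Y$. It remains to show that $f'$ belongs to $\Dom X_v$ and to $\Dom Z_v$.

Decompose $f'=f'_++f'_-$ and $W=W_+\oplus W_-$ according to the eigenvalues of $\sigma_e$. This operator commutes with $x_v$. Since $Y(b)f\in\widehat\Hi$, Lemma~\ref{lem:core} extends the equality
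\[\langle Y(b)f,\psi\rangle=\langle f,(Y_v+Y_{v+e})\psi\rangle\]
from $\psi\in W$ to all $\psi\in\Dom Y_v\cap\Dom Y_{v+e}$. By Lemma~\ref{lem:test}(3) we may take $\psi=Rw$ with $w\in W_+$, provided that $Y=X$ or that $e$ is short. We obtain
\begin{equation}\label{eq:bound}
|\langle f',Y_vw\rangle|=|\langle Y(b)f,Rw\rangle|\leq\|Y(b)f\|\,\|w\|\qquad(w\in W_+).
\end{equation}

The operator $X_v$ preserves $W_+$ and $W_-$. So~\eqref{eq:bound} says that $w\mapsto\langle f'_+,X_vw\rangle$ is bounded on $W$, and therefore $f'_+\in\Dom e^{x_v}$. If $e$ is long, then $f'_-=0$. If $e$ is short, then $Z_v$ exchanges $W_+$ and $W_-$. So~\eqref{eq:bound} says that $w\mapsto\langle f'_-,Z_vw\rangle$ is bounded on $W$, and therefore
\[f'_-\in\Dom e^{Nx_v}\subset\Dom e^{x_v}.\]
In both cases $f'\in\Dom X_v$, and consequently $X_vf'=R^{-1}X(b)f$.

Now $X(b)f$ belongs again to $\Sc_\e$. Thus $R^{-1}\Sc_\e$ is contained in $\Dom X_v$ and is stable under $X_v$. It is therefore contained in $\Dom X_v^N=\Dom e^{Nx_v}=\Dom Z_v$. This proves that $b\in\mathcal A$.

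\smallskip
\emph{Step 3: localization.} Let $a\in\U_\e$. Both $a$ and $a'=\theta^{-1}a$ belong to $\widehat\T$, which we grade by $\nu_e$. Since $\theta$ multiplies each monomial by a rational function of $T_e$, the homogeneous components satisfy $a_n=\theta(a'_n)$. For $n>0$, the element $a'_n$ is a linear combination of products $T_uT_v^n$ with $\nu_e(u)=0$, and $\theta(T_uT_v^n)=T_ub^n$. Hence $a$ is a finite linear combination of elements $T_ub^n$ with $\nu_e(u)\leq0$ and $n\geq0$.

Let $z=r\sum_{j\neq k}v_j$, where the $v_j$ are now those of the seed $\e$ and $r$ is a large integer. Then $\nu_e(z)=0$. By Proposition~\ref{prop:cluster}(1), $T_z$ and the finitely many $T_{z+u}$ belong to $\U_\e$. By Steps 1 and 2, $T_z$ and $T_za$ belong to $\mathcal A$. Since $\theta$ fixes $T_z$, we get, for $f\in\Sc_\e$,
\[Y(T_z)R^{-1}Y(a)f=R^{-1}Y(T_za)f=Y(T_z)Y(\theta^{-1}a)R^{-1}f.\]
The operator $Y(T_z)$ is invertible on $W^\times$, so $a\in\mathcal A$.
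\end{proof}

\subsection{Periods}

\begin{cor}\label{cor:two}
\leavevmode
\begin{enumerate}
\item If $\gamma$ is a period, then $K_\gamma=\Id$.
\item If $\gamma$ and $\delta$ are paths from the initial seed, $a\in\mathcal O_t(\X)$, and $w,w'\in W$, then
\[\bigl\langle K_\gamma X(\theta_\gamma^{-1}a)w,\ K_\delta w'\bigr\rangle=\bigl\langle K_\gamma w,\ K_\delta X(\theta_\delta^{-1}a^*)w'\bigr\rangle.\]
\end{enumerate}
\end{cor}

\begin{proof}
Let $\e$ be the initial seed and $u=\sum_i\hat e_i$. By Proposition~\ref{prop:cluster}, $T_u\in\U_\e$, and $\theta_\gamma$ is the identity if $\gamma$ is a period. By Proposition~\ref{prop:schwartz}, the selfadjoint operator $K_\gamma X_uK_\gamma^{-1}$ then agrees with $X_u$ on $W$. Since $W$ is a core for $X_u$, the two operators are equal. So $K_\gamma$ commutes with $|X_u|^{ir}=E(ru)$ for all real $r$. By~\eqref{eq:transl},
\[K_\gamma=E(ru)K_\gamma E(ru)^{-1}=\prod_{j=1}^\ell F_{d(c_j)}\bigl(x_{c_j}+2\pi\hbar r\,\omega(c_j,u),\ \sigma_{c_j},\ \rho_{c_j}\bigr)^{\varepsilon_j},\]
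where $d(c_j)$ is the multiplier of $c_j$. As $\gamma$ is tropical, $\omega(c_j,u)<0$ for every $j$. When $r\to+\infty$, each of these unitary factors tends strongly to the identity. This proves (1).

For (2), Proposition~\ref{prop:schwartz} shows that $f=K_\gamma w$ belongs to $\Sc_\e$ and that $X(a)f=K_\gamma X(\theta_\gamma^{-1}a)w$. Apply~\eqref{eq:int} to $\delta$ and $f$, and pair the result with $w'$.
\end{proof}

\subsection{Removing the frozen variables}\label{sec:descent}

The next lemma completes the proof of Theorem~\ref{teo:identity}.

\begin{lem}\label{lem:descent}
Corollary~\ref{cor:two} holds in every $\Hi_\lambda$.
\end{lem}

\begin{proof}
Write $\Lambda_\R=V\oplus V_0$, where $V_0$ is the radical. Then $\widehat\Lambda_\R$ is an orthogonal sum of symplectic spaces $V\oplus(V_0\oplus V_0^*)\oplus V'$. Its irreducible Weyl system is $\mathcal L_V\otimes L^2(V_0^*)\otimes\mathcal L_{V'}$, where $\mathcal L_V$ and $\mathcal L_{V'}$ are those of $V$ and $V'$. For $u\in V_0$, the operator $x_u$ is the multiplication by $\lambda\mapsto\lambda(u)$. Pulling back by the restriction map $\Sigma_{\widehat\Lambda}\to\Sigma$ embeds $\ell^2(\Sigma)$ in $\ell^2(\Sigma_{\widehat\Lambda})$, compatibly with $\sigma_v$ and $\rho_v$ for $v\in\Lambda$.

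Realize every $\Hi_\lambda$ on $\mathcal L_V\otimes\ell^2(\Sigma)$. Then $W$ does not depend on $\lambda$, the operators $K_\gamma$ are strongly continuous in $\lambda$, and the operators $X(a)$ depend on $\lambda$ through finitely many exponentials. Let $\chi\in L^2(V_0^*)$ and $w_0\in\mathcal L_{V'}$ be Gaussians. For $w\in W$, the vector $w\otimes\chi\otimes w_0$ is an entire vector of $\widehat\Hi$. Taking matrix coefficients between such vectors, Corollary~\ref{cor:two} gives the desired identities averaged against $|\chi(\lambda)|^2d\lambda$. Letting this measure tend to a Dirac mass proves the lemma.
\end{proof}

\section{Representations of the modular group}\label{sec:rep}

We prove the four parts of Theorem~\ref{teo:main} in turn, and then Corollary~\ref{cor:cases}.

\subsection{The projective representation}

To a pair $(\gamma,g)$ we associate the quantum automorphism $\theta_\gamma g$ and the unitary operator $K_\gamma U_g\colon\Hi_\lambda\to\Hi_{\lambda\circ g^{-1}}$. Pairs are composed by $(\gamma,g)(\gamma',g')=(\gamma\cdot g\gamma',gg')$ and inverted by reversing the path. Both assignments respect these operations, the second one up to a scalar. So it suffices to show that, if $\theta_\gamma g$ is trivial at $t=1$, then $\theta_\gamma g$ is trivial and $K_\gamma U_g$ is a scalar.

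Suppose that we change the sign of a mutation of $\gamma$, performed at $e$. At the same time, we transform the rest of the path and $g$ by the appropriate $g_e^{\pm1}$. By~\eqref{eq:signs} and~\eqref{eq:gauss}, this does not change $\theta_\gamma g$, and it changes $K_\gamma U_g$ only by a scalar. By Proposition~\ref{prop:cluster}(2), we may therefore assume that $\gamma$ is tropical. Then~\eqref{eq:series} forces $g=\Id$, so $\gamma$ is a period. Proposition~\ref{prop:cluster}(3) and Theorem~\ref{teo:identity} give $\theta_\gamma=\Id$ and $K_\gamma=\Id$.

This proves Theorem~\ref{teo:main}(1), with $K(\phi)=K_\gamma U_g$ and $\phi\lambda=\lambda\circ g^{-1}$.

\subsection{The algebra of functions}

Let $\mathcal D_\lambda$ be the sum of the spaces $K_\delta W$, over the paths $\delta$ from the initial seed. For $a\in\mathcal O_t(\X)$, define
\[\pi_\lambda(a)\sum_\delta K_\delta w_\delta=\sum_\delta K_\delta\,X(\theta_\delta^{-1}a)\,w_\delta.\]
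If $\sum K_\delta w_\delta=0$, then the right hand side is orthogonal to $W$ by Corollary~\ref{cor:two}(2) and Lemma~\ref{lem:descent}. It thus vanishes, and $\pi_\lambda$ is well defined. It is multiplicative, and the same corollary says that it is a $*$-representation.

Let $\phi$ be represented by $(\gamma,g)$. Then
\[K(\phi)K_\delta w=K_{\gamma\cdot g\delta}U_gw,\qquad\theta_{\gamma\cdot g\delta}^{-1}(\phi a)=g\,\theta_\delta^{-1}a.\]
These two formulas give Theorem~\ref{teo:main}(2).

\subsection{Decomposition by components}

The monomials in the coordinates of the chart at the end of $\gamma$ act by the selfadjoint operators $K_\gamma X_vK_\gamma^{-1}$. By Lemma~\ref{lem:comp}, a component of $\X^\flat$ is a $\mathcal G$-orbit $C\subset\Sigma$. Put $\Hi_{\lambda,C}=L^2(\R^m)\otimes\ell^2(C)$. The operator $R_e$ only connects the orthants $s$ and $s\circ g_e$. Hence $\Hi_{\lambda,C}$ reduces all the $K_\gamma$ and all the coordinates, and $K(\phi)$ permutes these subspaces through $g$.

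Conversely, let $B$ be a bounded operator commuting with the spectral projections of all the coordinates. Then $B$ commutes with all the $\sigma_v$ and $E(u)$, so it is the multiplication by a function $\beta$ on $\Sigma$. For the same reason, if $e$ is an initial seed vector, $R_e^{-1}BR_e$ is the multiplication by a function $\beta'$. Suppose that $s'=s\circ g_e$ differs from $s$. The blocks of $R_e$ from $s$ to $s$ and from $s$ to $s'$ are
\[\Phi^\hbar(x_e-\pi i)\quad\text{and}\quad-Qe^{Nx_e}\Phi^\hbar(x_e-\pi i).\]
Both are nonzero, so $\beta R_e=R_e\beta'$ gives $\beta(s)=\beta'(s)=\beta(s')$. The commutant is thus spanned by the projections onto the $\Hi_{\lambda,C}$. This means that these subspaces are irreducible and pairwise inequivalent.

On the orbit $\{1\}$ we have $R_e=\Phi^{d\hbar}(x_e)$, which is the intertwiner of Fock and Goncharov. This proves Theorem~\ref{teo:main}(3).

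\subsection{The classical limit}\label{sec:limit}

Let $\xi$ be a semipositive point of the initial chart, and let $\lambda$ be the restriction of $\log|\xi|$ to the radical. We say that unit vectors $\psi_N\in\Hi_\lambda$, one for each $N$, \emph{concentrate at} $\xi$ if for all $v\in\Lambda$ and $u\in\Lambda_\R$
\[\sigma_v\psi_N=\sgn\xi(v)\,\psi_N+o(1),\qquad E(u)\psi_N=e^{i\log|\xi|(u)}\psi_N+o(1).\]
Equivalently, the spectral distribution of each $X_v$ tends to the Dirac mass at $\xi(v)$. Gaussian coherent states in the orthant $\sgn\xi$ are an example. The \emph{transform} of $\xi$ by $\phi\in\Gamma$ is the point $v\mapsto(\phi T_v)(\xi)$. We call $\xi$ \emph{generic} if, along a path representing $\phi$, no mutation takes place at a coordinate equal to $-1$.

For real $b$, formula~\eqref{eq:Phi} gives
\begin{equation}\label{eq:asym}
\log\frac{\Phi^h(z+2\pi hb)}{\Phi^h(z)}\ \xrightarrow[h\to0]{}\ \frac{ib}2\int_\Omega\frac{e^{-ipz}}{\sinh(\pi p)}\frac{dp}p=-ib\log(1+e^z).
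\end{equation}
This holds locally uniformly for real $z$, by dominated convergence. It also holds locally uniformly on the half line $\operatorname{Re}z<0$, $\operatorname{Im}z=-\pi$. To see this, turn both ends of $\Omega$ upwards by the angle $\pi/4$. On these rays the integrand is $O(e^{\operatorname{Re}z\operatorname{Im}p+2\pi h|b||p|})$, uniformly in $h$.

\begin{proof}[Proof of Theorem~\ref{teo:main}(4)]
The statement is clear for $U_g$, so we consider a single mutation, with operator $R_c^\varepsilon$. We are free to change its sign, and we choose it so that $|\xi(c)|\leq1$. By genericity, $1+\xi(c)>0$. Put $h=d\hbar$ and $z_0=\log|\xi(c)|$. Put $\eta=0$ if $\xi(c)>0$, and $\eta=\pi$ otherwise. In the second case $z_0<0$.

Up to an error $o(1)$, we may assume that $\psi_N$ lies in the orthant $\sgn\xi$, and that its spectral support for $x_c$ shrinks to $z_0$. If $\eta=\pi$, then $e^{Nz}\to0$ uniformly near $z_0$. So in both cases
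\[R_c^{-\varepsilon}\psi_N=\Psi(x_c)\psi_N+o(1),\qquad\Psi(z)=\Phi^h(z-i\eta)^{-\varepsilon},\]
and $|\Psi|\to1$ uniformly near $z_0$. The vector $\Psi(x_c)\psi_N$ lies in the same orthant as $\psi_N$. By~\eqref{eq:transl} and~\eqref{eq:asym},
\begin{align*}
E(u)\Psi(x_c)\psi_N&=\Psi\bigl(x_c+2\pi h\nu_c(u)\bigr)E(u)\psi_N\\
&=e^{i\log|\xi|(u)}(1+\xi(c))^{i\varepsilon\nu_c(u)}\,\Psi(x_c)\psi_N+o(1).
\end{align*}
Thus $R_c^{-\varepsilon}\psi_N$ concentrates at the point $v\mapsto\xi(v)(1+\xi(c))^{\varepsilon\nu_c(v)}=(\theta_c^\varepsilon T_v)(\xi)$.
\end{proof}

\subsection{Numbers of orthants}

\begin{proof}[Proof of Corollary~\ref{cor:cases}]
A triangulation has $2\kappa$ triangles and $3\kappa$ edges. In type $C_n$, a reduced word for $w_0$ has $n(n-1)$ short letters. By (G2), each triangle carries $(n-1)^2$ short coordinates and each edge carries $n-1$. The total is $(n-1)(2n+1)\kappa$, and (1) follows from Theorems~\ref{teo:locus} and~\ref{teo:main}.

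For $G=\PGL_2$, the coordinate of an edge is positive exactly when its two triangles have the same Maslov index. The sign vectors of $\PSL(2,\R)$-local systems thus correspond to the functions from the set of triangles to $\{\pm1\}$, up to a global sign. The Euler number is, up to sign, half the sum of such a function; see~\cite{Ka05} and~\cite[Section~4.12]{AGRW}. The transvection of an edge exchanges the values on its two triangles. Since the dual graph is connected, these exchanges generate all the permutations of the triangles. So the sign vectors of Euler number $\pm k$ form a single $\mathcal G$-orbit, which has the stated cardinality and is invariant under the mapping class group. Theorem~\ref{teo:main} gives (2).
\end{proof}

\end{document}
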